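\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bbp}{\mathbb P}
\newcommand{\bbe}{\mathbb E}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{A regeneration approach for quenched limit theorems for the Lorentz gas with random vacancies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
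\begin{abstract}
We pass from billiards that are random in time to a billiard that is random in space. Discs of a small fixed radius are placed at the points of a random subset of $\Z^2$, for example a Bernoulli subset of any density. For almost every configuration we prove an invariance principle with the superdiffusive normalisation $\sqrt{t\log t}$ and an explicit variance, together with recurrence and ergodicity. The proof extracts from the deterministic motion an exactly reversible random walk on the scatterers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Dragi\v cevi\'c, Froyland, Gonz\'alez-Tokman and Vaienti \cite{DFGTV} proved quenched limit theorems for cocycles of hyperbolic maps. Their last application is to the Lorentz gas: a periodic table is perturbed afresh at each collision by an ergodic driving system. The disorder in Lorentz's model is of a different kind. The scatterers are drawn once and then stay where they are. The particle decides which part of the environment it sees next, and it returns to places it has already seen. There is therefore no cocycle over an autonomous base, and no translation symmetry with which to twist a transfer operator. Finding the scaling limit of such a gas is a long-standing problem; see \cite{Le2,De,AL,DL2}.

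We first recall the periodic picture. With finite horizon the motion is diffusive \cite{BS}. A square lattice of disjoint discs has infinite horizon, because there are empty corridors between the rows. Bleher \cite{Bl} predicted that the displacement is then Gaussian on the scale $\sqrt{t\log t}$. This was proved by Sz\'asz and Varj\'u \cite{SV} and, in functional form, by Chernov and Dolgopyat \cite{CD}. Both proofs pass to a billiard on the torus. Once that reduction is lost, even a change of finitely many scatterers is difficult: Sz\'asz \cite{Sz} lists the persistence of Bleher's law under such a change as an open problem.

Here we show that the law survives the removal of any proportion, less than one, of the scatterers. Let $\om\subset\Z^2$ be a random set whose law $\bbp$ is stationary and ergodic under translations. We assume that for some $p_0>0$
\begin{equation}\label{tol}
\bbp\big(0\in\om\,\big|\,\om\setminus\{0\}\big)\ge p_0\quad\text{almost surely},
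\end{equation}
and we write $p=\bbp(0\in\om)$. The main example is the Bernoulli set of density $p\in(0,1]$. Put a disc of radius $r$ at each point of $\om$, and let $q(t)$ be the position of a unit speed particle that reflects elastically off the discs. Let $\mc V$ be the finite set of primitive vectors $v\in\Z^2$ for which $w_v:=|v|^{-1}-2r$ is positive, and define the non-random quantity
\begin{equation}\label{variance}
\Sigma^2:=\frac{1}{4\pi(1-p\pi r^2)}\sum_{v\in\mc V}|v|\,w_v^2 .
\end{equation}
There is an absolute constant $r_0>0$ such that the following theorems hold for all $0<r\le r_0$ and all such $\bbp$.

\begin{mainthm}[Quenched superdiffusive invariance principle]\label{thm:ip}
For $\bbp$-a.e.\ $\om$, and for every absolutely continuous distribution of the initial position and direction, the process
\[
\Big(\frac{q(tu)}{\sqrt{t\log t}}\Big)_{0\le u\le1}
\]
converges in law in $C([0,1],\R^2)$, as $t\to\infty$, to Brownian motion with covariance matrix $\Sigma^2\,\mathrm{Id}$.
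\end{mainthm}

\begin{mainthm}[Quenched recurrence and ergodicity]\label{thm:rec}
For $\bbp$-a.e.\ $\om$, the collision map is conservative and ergodic for the infinite Liouville measure. In particular, almost every trajectory hits every disc infinitely often.
\end{mainthm}

The disorder need not be weak, and no mixing of $\bbp$ is assumed. The variance depends on $\bbp$ only through the free area $1-p\pi r^2$. Both theorems rest on an exact reduction to a random conductance model.

\begin{mainthm}[Embedded reversible walk]\label{thm:walk}
Using auxiliary randomness, one can select a set of collision times, called cuts, such that the following holds for $\bbp$-a.e.\ $\om$. Almost every orbit has infinitely many cuts in both time directions. Given a cut at time $0$, the discs hit at successive cuts form an irreducible Markov chain on $\om$, whose transition probabilities are proportional to stationary symmetric conductances $\mathsf c_\om(a,b)$. In the stationary regime, averaged over $\om$, the number of collisions between consecutive cuts has finite moments of all orders.
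\end{mainthm}

The cuts are built in Section~\ref{sec:walk}. We write the Liouville measure as a product of almost local weights along the itinerary, and give each weight a random finite range. A cut is a back-scattering that no range crosses. At a cut the past and the future are independent, and time reversal makes the resulting chain reversible. Section~\ref{sec:freq} shows that cuts are frequent, using the estimates of Section~\ref{sec:growth}. In Section~\ref{sec:long} we compare the long jumps of the walk with the chords of the corridors, whose distribution does not depend on $\om$. Theorems~\ref{thm:ip} and~\ref{thm:rec} are proved in Section~\ref{sec:final}. The radius must be small in Section~\ref{sec:growth} and in the construction of the weights. We expect the results for all $r<1/2$, but we do not prove this.

To our knowledge, Theorem~\ref{thm:ip} is the first scaling limit for a Lorentz gas with frozen disorder at fixed density and fixed radius. Dolgopyat, Sz\'asz and Varj\'u \cite{DSV} treat local perturbations of a periodic gas with finite horizon. Stenlund \cite{St} redraws the scatterers in time, as in \cite{DFGTV}. Demers and Liverani \cite{DL1} prove loss of memory for a random gas whose dynamics is modified by gates, and Aimino and Liverani \cite{AL} study related deterministic walks. In the Boltzmann--Grad limit there are results of Marklof and Vinogradov \cite{MV} on free paths in the present model, and of Lutsko and T\'oth \cite{LuT} on Poisson scatterers. Recurrence is known for topologically typical gases and for random tubes \cite{Le2,CLS,LT}, and it implies ergodicity and the K-property under uniform geometric bounds \cite{Le1,CL}. Bou-Rabee and Dario \cite{BD} homogenise a random conductance model with the same critical tail. Their jump rates have the form $\mathbf a(x,y)|x-y|^{-d-2}$, whereas our long jumps follow finitely many directions, and we do not use their results.

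Several tools are borrowed. Standard pairs and the growth lemma come from \cite{CM,CD}; we reprove what we need, because the dependence of the constants on $\om$ matters. Random ranges as a route to regeneration go back to Lalley \cite{La} and Berbee \cite{Be}; see also \cite{CFF}. The last section uses the norm of Kipnis and Varadhan \cite{KV} and the forward--backward martingales of Lyons and Zheng \cite{LZ}.

\section{Preliminaries}\label{sec:prelim}
We identify $\R^2$ with $\C$. The constant $r_0$ will be reduced finitely many times. Positive constants $c,C$ may depend on $r$ and $\bbp$ and may change from line to line. Constants called \emph{absolute} depend on neither. A quantity is \emph{negligible} in a parameter $n$ if it is $O(n^{-K})$ for every $K$.

\subsection{The collision map}
Let $D_a$ be the closed disc of radius $r$ centred at $a$. A collision with $D_a$ is described by the point $a+re^{i\nu}$ and the outgoing direction $e^{i\theta}$, where $\ph=\theta-\nu\in(-\pi/2,\pi/2)$. These pairs $(\nu,\theta)$ form the set $M_a$. The collision map $T$ acts on $\bigsqcup_{a\in\om}M_a$. It preserves $d\mu=r\cos\ph\,d\nu\,d\theta$, which is the invariant measure $dy\,d\theta$ on oriented lines. Along an orbit we write $a_k,\nu_k,\theta_k,\ph_k$ for the coordinates, $q_k=a_k+re^{i\nu_k}$, and $\tau_k=|q_{k+1}-q_k|$. The reflection law is
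\begin{equation}\label{refl}
2\nu_k=\theta_{k-1}+\theta_k+\pi \pmod{2\pi}.
\end{equation}
Time reversal $(a_k,\nu_k)\mapsto(a_{-k},\nu_{-k})$ preserves $\mu$.

Let $\mm$ be the finite measure obtained by drawing $\om$ from $\bbp$ and, if $0\in\om$, a point from $\mu|_{M_0}$. It is invariant under $T$ followed by translation of the new disc to the origin, and Santal\'o's formula gives
\begin{equation}\label{santalo}
\int\tau_0\,d\mm=2\pi(1-p\pi r^2).
\end{equation}
We use \emph{mass transport} freely: the mean measure per unit cell of a stationary family of objects does not depend on which point is used to locate them.

Let $\delta_k$ be the distance from the segment $[q_k,q_{k+1}]$ to the discs of $\om$ other than $D_{a_k}$ and $D_{a_{k+1}}$. The \emph{margin} at time $k$ is $d_k=\min(\cos\ph_k,\delta_{k-1},\delta_k)$. For a fixed itinerary it is a Lipschitz function of $(\nu_{k-1},\nu_k,\nu_{k+1})$. The lines that miss a given disc by less than $\ep$ have measure $4\pi\ep$, so mass transport gives
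\begin{equation}\label{margin}
\mm(d_0<\ep)\le C\ep .
\end{equation}

\subsection{Regular configurations and corridors}
Let $R\ge2$. We call $\om$ \emph{$R$-regular} if every non-constant arithmetic progression of $R$ terms in $\Z^2$ contains a point $z$ with $z,z+i\in\om$. Put $\om^{[n]}=\om\cup\{z\in\Z^2:|z|>n\}$. Any progression contains $R/2$ points for which the pairs $\{z,z+i\}$ are disjoint. Hence \eqref{tol} gives
\begin{equation}\label{reg}
\bbp\big(\om^{[n]}\text{ is not $R$-regular}\big)\le Cn^4e^{-cR}.
\end{equation}
We prove estimates for regular configurations and transfer them to $\om$ by \eqref{reg}, with $R$ the square of a logarithm.

The lattice lines parallel to a primitive vector $v$ are $1/|v|$ apart. Their closed $r$-neighbourhoods are called \emph{walls}. If $v\in\mc V$, the walls are separated by \emph{corridors} of width $w_v$. A \emph{chord} is an oriented segment crossing a corridor from one side to the other.

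\begin{lemma}\label{lem:corr}
Let $\om$ be $R$-regular and $t\ge CR^2$.
\begin{enumerate}
\item A segment of length at least $t$ whose interior meets no disc lies in a corridor, apart from two end pieces of length at most $CR$ in the adjacent walls.
\item A flight of length in $[t,2t]$ contains a chord, and makes an angle comparable to $1/t$ with some $v\in\mc V$. The parallel flights across that corridor which end on the same disc have impact parameters filling an interval $(r-\eta,r)$, where $c/t\le\eta\le CR/t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q=20R/r$. By Dirichlet's theorem there is a primitive $v$ with $|v|\le2Q$ whose angle $\alpha$ with the segment satisfies $|v|\,|\sin\alpha|\le1/Q$. The segment cannot advance by more than $R|v|$ inside one wall, since it would meet a disc. During such an advance it moves sideways by at most $r/10$. If the walls covered the plane, a piece advancing by $3R|v|$ would lie in two walls, which is impossible. So $v\in\mc V$, and the segment cannot cross a wall. This proves (1).

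A flight starts and ends in walls, and a chord has length $w_v/|\sin\alpha|$. Let $g\in[1,R|v|]$ be the distance from the terminal disc to the preceding disc of the same wall. The rays that clear the preceding disc and hit the terminal one fill the stated interval, with $\eta=g|\sin\alpha|$.
\end{proof}

Let $\nn$ be the product of $\bbp$ with the measure $dy\,d\theta$ on chords that start in $[0,1)^2$. Lines enter a corridor with density $|\sin\alpha|\,d\alpha$ per unit length of its side, and there are $|v|$ corridors per unit width. So the chords of length greater than $t$ with direction near $v$ have mass $(1+o(1))|v|w_v^2t^{-2}$. Writing $\vec\gamma$ for the vector of a chord $\gamma$, we get, as $t\to\infty$,
\begin{equation}\label{At}
A_t:=\int_{t\le|\gamma|<2t}\vec\gamma\otimes\vec\gamma\;d\nn\longrightarrow(2\log2)\,S,
\qquad S:=\frac12\sum_{v\in\mc V}|v|w_v^2\;\mathrm{Id}.
\end{equation}
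By Lemma~\ref{lem:corr} and \eqref{reg}, outside a negligible set a flight longer than $t$ contains a chord longer than $t/2$. Therefore
\begin{equation}\label{tautail}
\mm(\tau_0>t)\le Ct^{-2}.
\end{equation}

\section{Growth and steering of unstable curves}\label{sec:growth}
In this section $\om$ is $R$-regular. Define the strips $\mathbb H_k=\{(k+1)^{-2}<\cos\ph\le k^{-2}\}$ for $k\ge1$. A \emph{standard curve} is a graph $W=\{\nu=\nu(\theta)\}$ in one strip of one $M_a$, such that $1/4\le\nu'\le1/2$ and $\nu'$ is $1$-Lipschitz. Its length $|W|$ is measured in $\theta$, and is comparable to the range of $\ph$. A \emph{standard pair} is such a curve with a probability density whose logarithm is $\frac13$-H\"older with constant $C_0$. A \emph{standard family} is a mixture of standard pairs, and $Z$ denotes the mean of $1/|W|$ over the family.

On a piece of $W$ whose rays hit a given disc, \eqref{refl} yields
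\begin{equation}\label{J}
J:=\Big|\frac{d\theta_1}{d\theta}\Big|=1+\frac{2(\tau+r\nu'\cos\ph)}{r\cos\ph_1}\ge\frac1r,
\qquad \frac{d\nu_1}{d\theta_1}=\frac12\Big(1-\frac1J\Big).
\end{equation}
As functions of $\theta_1$, both $r\cos\ph_1$ and $\tau+r\nu'\cos\ph$ are Lipschitz, with constant an absolute multiple of $r$. The strip $\mathbb H_k$ has width comparable to $k^{-3}$, so $\log\cos\ph_1$ is $\frac13$-H\"older on it with an absolute constant. Thus, for an absolute $C_0$ and small $r$, the image of a standard family, cut at singularities and at the boundaries of the strips, is again standard. The same applies to the image of a point source ($\nu'=0$). The curves obtained at time $k$ are called \emph{components}. We write $W_k$ for the component containing the orbit, and $Z_k$ for the value of $Z$ at time $k$.

\begin{lemma}\label{lem:growth}
For every standard family, $Z_k\le2^{-k}Z_0+R^C$, and the following probabilities satisfy
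\[
P(|W_k|<\ep)\le\ep Z_k,\qquad P(\tau_k>s)\le R^CZ_k/s,\qquad P(d_k<\ep)\le R^C(Z_{k-1}+Z_k)\ep^{1/3}.
\]
\end{lemma}
\begin{proof}
For a single pair, $Z_1\le C_1|W|^{-1}\sum_V(\min_VJ)^{-1}$, where $C_1$ is absolute and $V$ runs over the preimages of the components. Divide $W$ into maximal intervals on which $T$ is smooth. An interval on which $\tau\ge t$ and $\cos\ph_1\le\ep$ contributes at most $C_2r\sqrt\ep/t$ to the sum, with $C_2$ absolute.

Each interior endpoint of such an interval is a ray whose first contact with a disc is a tangency, and each disc is tangent to at most four rays of $W$. By Lemma~\ref{lem:corr}, at most $CR^4+Ct$ discs can be reached from a given disc by flights of length at most $t$. So for $t\ge CR^4$ there are at most $Ct$ intervals with $\tau\in[t,2t]$. On them $\cos\ph_1\le C\sqrt{R/t}$, and together they contribute at most $C(R/t)^{1/4}$. Choose $t_0=R^C$ so that all intervals with $\tau\ge t_0$ contribute at most $r$. The other intervals number at most $Ct_0^2$, so the whole sum is at most $R^C$.

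Now let $|W|\le\ep$ with $\ep t_0$ small. Up to distance $t_0$ the lines of $W$ stay within $C\ep t_0$ of each other. A disc tangent to one of them is hit only with $\cos\ph_1\le C\sqrt{\ep t_0}$. Any other disc that is hit meets all these lines. Only the nearest such disc is hit, and it is hit on a single interval, since each shadow contains an end of $W$. The sum is then at most $r+2C_2r+Ct_0^2(\ep t_0)^{1/4}$. For small $r$ and $\ep=R^{-C}$ this is below $1/(2C_1)$. Hence $Z_1\le Z_0/2+R^C$ for every family.

A set $A$ has probability at most $C_1Z_k\sup_W|A\cap W|$ at time $k$. By Lemma~\ref{lem:corr}, $\{\tau>s\}$ meets a standard curve in length at most $R^C/s$. The set $\{\tau\le s,\ \delta_0<\ep\}$ meets it in length at most $Cs^2\ep$, and $\{\cos\ph<\ep\}$ in length at most $C\ep$. Take $s=\ep^{-1/3}$.
\end{proof}

The \emph{axis directions} are $\pm1,\pm i$. A standard curve is \emph{open towards} an axis direction $e$ if its directions form the arc of radius $1/10$ about $e$.

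\begin{lemma}\label{lem:steer}\quad
\begin{enumerate}
\item Let $W\subset M_a$ be open towards $e$, and let $b$ be the next point of $\om$ from $a$ in direction $e$. Then $TW\cap M_b$ contains curves open towards each axis direction other than $e$.
\item If $|W|\ge R^{-K}$, there are a subcurve $V$ and $n\le C_K\log R$ with the following properties. The curves $T^jV$, $j\le n$, are standard, $J\le R^{C_K}$ at each step, and $T^nV$ is open towards $1$ or $-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
A sector of angle $|W|/3$ contains a unit disc at distance $O(1/|W|)$ from its vertex. So the middle third of the directions of $W$ contains a primitive vector $v$ with $|v|\le C_3/|W|$, where $C_3$ is absolute. In (1) we take $v=e$.

Suppose first that $|W|$ exceeds a given absolute constant, and let $r$ be small compared with it. Let $b$ be the next point of $\om$ from $a$ in direction $v$. The convex hull of $D_a\cup D_b$ meets no other disc, so the rays of $W$ hit $D_b$ with every impact parameter. The part of the image in $\mathbb H_1$ contains all directions at an angle greater than $2\arcsin(1/4)+O(r)$ from $v$, and this bound is less than $\pi/4-1/10$. This proves (1), and (2) for such $W$.

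It remains to show that every $W$ has a subcurve whose image is standard, of length at least $c_0\min(1,|W|/r)$, with $c_0$ absolute and $J\le(R/|W|)^C$. For small $r$ the length then doubles at each step until it reaches $c_0$.

Let $y$ be the coordinate perpendicular to $v$, vanishing on the ray of $W$ with direction $v$. Put $h=\min(r,c_1|W|)$, where $c_1$ is absolute and so small that $2h\le\min(1/|v|,|W|/10)$. At least one of the intervals $(r,r+h)$ and $(r+h,r+2h)$ contains the ordinate of no lattice line. Let $h_+=h$ or $2h$ accordingly, and define $h_-$ in the same way on the other side. Then every lattice disc that meets the band $\{-h_-<y<h_+\}$ covers a range of $y$ of length at least $h$ inside it.

The discs meeting the band are at least $1/2$ apart along it. Let $D$ be the first one belonging to $\om$ ahead of the source. It lies within distance $R|v|$, because the discs on the lattice line through $a$ meet the band. The rays of $W$ sweep the whole band at the location of $D$. Those that are still in the band there have not left it before, so they can hit only $D$. Their impact parameters fill an interval of length at least $h/2$. Thus $\sin\ph_1$ fills an interval of length $\lambda=h/(2r)$. On the middle half of that interval $\cos\ph_1\ge\sqrt\lambda/2$, and there the strips have width at least an absolute multiple of $\lambda^{3/4}\ge\lambda$. One strip therefore contains the required image.
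\end{proof}

\section{Building the random walk}\label{sec:walk}
\subsection{Words and weights}
A \emph{word} on a finite or infinite interval of $\Z$ consists of centres $a_k\in\Z^2$, with $a_{k+1}\ne a_k$, and angles $\bar\nu_k$. At an endpoint of the interval $\bar\nu_k$ is arbitrary. At an interior point it is one of the two solutions of \eqref{refl} with $\theta_j$ replaced by $\arg(a_{j+1}-a_j)$. The \emph{formal orbit} of the word is the solution of
\begin{equation}\label{formal}
\nu_k=\bar\nu_k+\frac{\eta_{k-1}+\eta_k}2,\qquad
\eta_k=\arg\frac{q_{k+1}-q_k}{a_{k+1}-a_k}\in\Big(-\frac\pi2,\frac\pi2\Big),
\end{equation}
at interior points, with $\nu_k=\bar\nu_k$ at endpoints. Put $\kappa=\sqrt{4r}$. The right side of \eqref{formal} is $\kappa^2$-Lipschitz in $(\nu_{k-1},\nu_k,\nu_{k+1})$ for the maximum norm. So the formal orbit exists and is unique. It obeys \eqref{refl}, and we use for it the notation of Section~\ref{sec:prelim}. Every billiard orbit, and every finite segment of one, is the formal orbit of exactly one word. A formal orbit is a billiard orbit precisely when all $a_k$ lie in $\om$ and all $\cos\ph_k$ and $\delta_k$ are positive.

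Two words \emph{agree in the window} $(k,\ell)$ if they have the same centres at all $j$ with $|j-k|\le\ell$, and the same angles and endpoints at all $j$ with $|j-k|<\ell$. Their formal orbits then satisfy
\begin{equation}\label{shadow}
|\nu_j-\tilde\nu_j|\le\pi\kappa^{2(\ell-|j-k|)},\qquad |j-k|\le\ell .
\end{equation}

Let $\Theta$ be the tridiagonal matrix, indexed by the interior points, whose $k$-th row is
\[
\frac{r\cos\ph_k}{2}\Big(-\frac1{\tau_{k-1}},\ \frac1{\tau_{k-1}}+\frac1{\tau_k},\ -\frac1{\tau_k}\Big).
\]
Its absolute row sums are at most $\kappa^2$, so $u_k=(\log(I+\Theta))_{kk}$ is defined by the power series. At interior points define the \emph{weight}
\[
\psi_k=\one\{a_k\in\om,\ d_k>0\}\;\frac{r\cos\ph_k}{2\sqrt{\tau_{k-1}\tau_k}}\;e^{-u_k}.
\]
At an endpoint put $\psi_k=\one\{a_k\in\om\}\,r(\cos\ph_k)_+\tau^{-1/2}$, where $\ph_k$ and $\tau$ refer to the adjacent flight.

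\begin{lemma}\label{lem:gibbs}
The distribution under $\mu$ of the word on $[-n,n]$ has density $\prod_{|k|\le n}\psi_k$ with respect to counting measure on the discrete letters times $d\nu_{-n}\,d\nu_n$.
\end{lemma}
\begin{proof}
The product is positive exactly on billiard orbits. Vary $\theta_{-n}$ with $\nu_{-n}$ fixed. With the usual sign changes at reflections, the transversal displacements $y_k$ satisfy $y_{-n}=0$ and the Jacobi equation
\[
\frac{y_{k+1}-y_k}{\tau_k}-\frac{y_k-y_{k-1}}{\tau_{k-1}}=\frac{2y_k}{r\cos\ph_k}.
\]
The recursion for tridiagonal determinants gives
\[
\Big|\frac{dy_n}{d\theta_{-n}}\Big|=\det(I+\Theta)\prod_{k=-n}^{n-1}\tau_k\prod_{|k|<n}\frac2{r\cos\ph_k}.
\]
Now use $|dy_n|=r\cos\ph_n|d\nu_n|$, $\det(I+\Theta)=\exp\sum u_k$ and $d\mu=r\cos\ph_{-n}\,d\nu_{-n}\,d\theta_{-n}$.
\end{proof}

For $\ell\ge1$, let $\psi_{k,\ell}$ be the infimum of $\psi_k$ over all words that agree with the given one in the window $(k,\ell)$. Put $\psi_{k,0}=0$. These numbers increase with $\ell$ and depend only on the window. An \emph{axis itinerary} is one in which each step goes to the next point of $\om$ in an axis direction, and no two consecutive steps have the same direction. With the outward choice of the angles $\bar\nu_k$, its formal orbits have $d_k\ge1/2$ at interior points.

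\begin{lemma}\label{lem:marks}
For a billiard orbit with $d_k\ge\kappa^\ell$, and for any segment of it containing $k$, we have $\psi_{k,\ell}\ge(1-C\kappa^\ell)\psi_k$. If $a_{k-1},a_k,a_{k+1}$ is an axis itinerary, then $\psi_{k,1}\ge c\psi_k$.
\end{lemma}
\begin{proof}
By \eqref{shadow}, changing the word outside the window changes $\cos\ph_k$, $d_k$ and the adjacent flight lengths by $O(\kappa^{2\ell})$. The entry $(\Theta^m)_{kk}$ involves only rows within $m/2$ of $k$. It changes by $O(m\kappa^{m+2\ell})$ if $m\le2\ell-4$, and by at most $2\kappa^{2m}$ in any case. So $u_k$ changes by $O(\kappa^{2\ell})$, which proves the first claim. For the second, all the competing words have $d_k\ge1/2$, $|u_k|\le1$ and comparable flight lengths.
\end{proof}

\subsection{Cuts}
Given a billiard orbit, choose independent \emph{ranges} $\ell_k\ge1$ with
\[
P(\ell_k\le\ell)=\psi_{k,\ell}/\psi_k .
\]
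From now on $\mu$ and $\mm$ include these ranges. They remain invariant under the dynamics and under time reversal. For $a\in\om$, let $a^+$ be the next point of $\om$ to the right of $a$. A time $k$ is a \emph{cut} if
\begin{equation}\label{cut}
a_{k-1}=a_{k+1}=a_k^+\qquad\text{and}\qquad \ell_j\le|j-k|+1\quad\text{for all }j\in\Z .
\end{equation}
Let $\mc C_a$ be the event that $0$ is a cut and $a_0=a$. It is invariant under time reversal.

\begin{proposition}\label{prop:indep}
If $\mu(\mc C_a)>0$, then under $\mu(\,\cdot\,|\,\mc C_a)$ the past $(a_k,\bar\nu_k,\ell_k)_{k<0}$ and the future $(a_k,\bar\nu_k,\ell_k)_{k>0}$ are independent.
\end{proposition}
\begin{proof}
Define ranges $\ell^n_k$, $|k|\le n$, by the same rule applied to the segment of the orbit on $[-n,n]$. By Lemma~\ref{lem:gibbs}, the word and these ranges have joint density
\[
\prod_{|k|\le n}\big(\psi_{k,\ell^n_k}-\psi_{k,\ell^n_k-1}\big).
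\]
Let $\mc C^n_a$ be the analogue of $\mc C_a$. On this event $a_{-1},a_0,a_1$ and $\bar\nu_0$ are fixed, and $\ell_0^n=1$. Apart from these fixed letters, the factors with $k>0$ involve only the future, and those with $k<0$ only the past. The conditions defining words and the event $\mc C_a^n$ split in the same way. So past and future are independent given $\mc C_a^n$.

By \eqref{margin} and the Borel--Cantelli lemma, for a.e.\ $\om$ almost every orbit has $d_k\ge\kappa^{|k|}$ for all large $|k|$. For such $k$, Lemma~\ref{lem:marks} shows that $\ell^n_k>|k|$ has conditional probability at most $C\kappa^{|k|}$, uniformly in $n$, and likewise for $\ell_k$. For fixed $k$, the same lemma shows that the conditional law of $\ell^n_k$ converges to that of $\ell_k$. Hence $\mu(\mc C^n_a\cap E)\to\mu(\mc C_a\cap E)$ for every event $E$ involving finitely many letters and ranges. Independence passes to the limit.
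\end{proof}

Suppose that $k$ is a cut. Whether an earlier time $k'$ is a cut then depends only on the past of $k$, since $\ell_j\le j-k+1$ implies $\ell_j\le j-k'+1$ for $j\ge k$. The symmetric statement holds for later times. So Proposition~\ref{prop:indep} shows that the marked word starts afresh at each cut, with a law that depends only on the disc. In particular the discs $Y_0,Y_1,\dots$ hit at successive cuts form a Markov chain. Its transition probabilities are proportional to
\[
\mathsf c(a,b)=\mu\big(\mc C_a\cap\{\text{the next cut is at the disc }b\}\big).
\]
Invariance of $\mu$ under $T$ and under time reversal gives $\mathsf c(a,b)=\mathsf c(b,a)$.

\section{Frequency of cuts and connectivity}\label{sec:freq}
\subsection{Waiting for a cut}
Fix a large $m_0$, depending only on $r$. Call a time $k$ \emph{$L$-good} if $a_j$ alternates between $a_k$ and $a_k^+$ for $|j-k|\le m_0$, and $d_j\ge\kappa^{|j-k|}$ for $m_0\le|j-k|\le L$. By Lemma~\ref{lem:marks}, given an orbit for which $k$ is $L$-good,
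\begin{equation}\label{local}
P\big(\ell_j\le|j-k|+1\text{ for }|j-k|\le L\big)\ge c .
\end{equation}

\begin{lemma}\label{lem:trial}
Let $\om$ be $R$-regular and $L\ge C\log^2R$. Start from a standard pair of length at least $2^{-L}$. The components at time $6L$ all of whose points have an $L$-good time in $[3L,4L]$ have total probability at least $\exp(-C\log^3R)$.
\end{lemma}
\begin{proof}
By \eqref{J}, for $j\le5L$ the margin $d_j$ varies by at most $Cr^L\le\kappa^L$ on a component at time $6L$. It therefore suffices to produce, with the stated probability, an $L$-good time whose margins are twice as large as required.

Let $k_1=3L$ and $\ep=R^{-K}$, with $K$ a large constant. By Lemma~\ref{lem:growth}, with probability at least $1/2$ we have $|W_{k_1}|\ge\ep$ and $d_{k_1-j}\ge2\ep\kappa^j$ for $1\le j\le L$. Along $W_{k_1}$, the function $d_{k_1-j}$ is $Cr^j$-Lipschitz. So each component containing such a point has a subcurve of length $c\ep$ on which
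\[
d_{k_1-j}\ge\ep\kappa^j,\qquad1\le j\le L .
\]
Apply Lemma~\ref{lem:steer}(2) to this subcurve. At a time $k_2\le k_1+C\log R$ we obtain a curve open towards $1$ or $-1$. Then apply Lemma~\ref{lem:steer}(1) to bounce $2m+2$ times between two horizontal neighbours $a,a^+$, where $m$ is a large multiple of $\log^2R$. We end with an open curve at time $k_3$. The total expansion since $k_1$ is at most $\exp(C\log^3R)$, so this curve has conditional probability at least $\exp(-C\log^3R)$. Let $k\in\{k_2+m,k_2+m+1\}$ be the time with $a_k=a$.

At time $k_2$ the retained points lie within $O(r)$ of the middle of the open curve. So for $k_1\le j<k_2$ they are at distance at least $\exp(-C\log^2R)$ from the ends of a standard curve on which $T$ is smooth. Turning a ray by $O(\delta_j)$ would make it hit another disc. Hence $d_j\ge\exp(-C\log^2R)$ for $k_1\le j\le k_2$, with $C$ independent of $m$. During the bounces $d_j\ge1/2$. For our choice of $m$, all required margins before $k_3$ are therefore satisfied.

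Finally, apply Lemma~\ref{lem:growth} to the open curve at time $k_3$. The conditional probability that $d_j<2\kappa^{j-k}$ for some $j\ge k_3$ is at most $R^C\kappa^{m/3}\le1/2$.
\end{proof}

\begin{proposition}\label{prop:tail}
The quantity $\mm(\text{there is no cut in }[1,n])$ is negligible in $n$.
\end{proposition}
\begin{proof}
Let $R=L=\lceil\log^2n\rceil$, and suppose first that $\om$ is $R$-regular. Cutting the lines $2\nu-\theta=\mathrm{const}$ into strips represents the normalised measure $\mu|_{M_0}$ as a standard family with $Z\le C\sum k^{-2}$. Divide $[0,n]$ into blocks of length $6L$. By Lemma~\ref{lem:growth}, the probability that some block starts on a component shorter than $2^{-L}$ is negligible. By Lemma~\ref{lem:trial}, a block that starts on a longer component succeeds with conditional probability at least $n^{-o(1)}$, and success is determined by the component at the end of the block. So outside a negligible set, at least $\sqrt n$ blocks contain an $L$-good time at distance at least $2L$ from their ends.

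For general $\om$, apply this to $\om^{[n^K]}$, using \eqref{reg}. The two orbits and their margins agree up to time $n$ unless some flight is longer than $n^{K-2}$. By \eqref{tautail} that event has measure $O(n^{5-2K})$, and $K$ is arbitrary.

By \eqref{margin} and Lemma~\ref{lem:marks}, outside a further negligible set we have $\ell_j\le\max(L,\dist(j,[0,n]))$ for all $j$. Then an $L$-good time in $[1,n]$ is a cut as soon as the event in \eqref{local} occurs. Given the orbit, these events are independent for different blocks. They all fail with probability at most $(1-c)^{\sqrt n}$.
\end{proof}

Let $\Pi$ be the restriction of $\mm$ to the event that $0$ is a cut, and let $|\Pi|$ be its mass. An \emph{excursion} is the part of an orbit between consecutive cuts. We write $N$ for its number of flights, $\mc L$ for its length, and $\xi=Y_1-Y_0$. The shift to the next cut preserves $\Pi$. Integrating a sum over the excursion against $\Pi$ is the same as integrating one term against $\mm$ (Kac's formula).

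\subsection{A Poincar\'e inequality}
For a bounded measurable function $f$ of the environment, write $f(a)=f(\om-a)$ for $a\in\om$, and put
\[
\mc E(f)=\int\big(f(Y_1)-f(Y_0)\big)^2d\Pi .
\]
Extend $f$ to $\Z^2$ by $F(z)=f(a)$, where $a$ is the first point of $\om$ among $z,z+1,z+2,\dots$. Let $\osc_\rho F=\max_{|z|\le\rho}|F(z)-F(0)|$.

\begin{proposition}\label{prop:osc}
For a.e.\ $\om$ the conductances $\mathsf c$ connect all of $\om$. Moreover, for every $\ep>0$ and $\rho\ge2$,
\[
\|\osc_\rho F\|_{L^{3/2}(\bbp)}\le C_\ep\,\rho^{1+\ep}\,\mc E(f)^{1/2}.
\]
\end{proposition}
\begin{proof}
Let $s$ be large and $R=L=\lceil\log^2s\rceil$, and suppose that $\om^{[s]}$ is $R$-regular. Let $a,a'\in\om$ be neighbours in a row or a column, within distance $3R$ of the origin, with $a'$ above or to the right of $a$. There is an axis itinerary on an interval $[-n,n]$ that first bounces between $a$ and $a^+$, then makes at most four steps, and then bounces between $a'$ and $(a')^+$. (If $a'=a^+$, insert a return trip from $a'$ to its upper neighbour.) Take $n$ to be a large multiple of $\log R$. Choose bounded times $k<k'$ with $a_k=a$ and $a_{k'}=a'$, each at least $m_0$ steps inside its run of bounces.

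Let $B$ be the set of orbits with this itinerary whose two end normals are within $1/2$ of the direction of the adjacent centre. Lemma~\ref{lem:gibbs} gives $\mu(B)\ge R^{-Cn}=s^{-o(1)}$. Fixing $\nu_{-n}$ represents the image of $\mu(\,\cdot\,|B)$ at time $n$ as a standard family with $Z\le1$. Apply Lemma~\ref{lem:growth} in $\om^{[s]}$. With conditional probability at least $3/4$, the orbit stays within distance $s/2$ and satisfies $d_j\ge\kappa^{j-k'}$ for $n\le j\le L$. By time reversal the same holds for $-L\le j\le-n$, with $k-j$ in the exponent.

By \eqref{margin}, the orbits starting within $CR$ of the origin that have $d_j<\kappa^{|j|/2}$ for some $|j|\ge L$ have expected measure at most $R^Ce^{-cL}$. Outside a negligible set of $\om$, their measure is less than $\mu(B)/4$. On a quarter of $B$ we then have $d_j\ge\kappa^{\dist(j,[k,k'])}$ whenever this distance is at least $m_0$. There, by Lemma~\ref{lem:marks}, both $k$ and $k'$ are cuts with conditional probability at least $c$. There are boundedly many patterns of cuts between them. So $a$ and $a'$ are joined, within distance $CR$ of the origin, by a path of bounded length whose edges have conductance at least $s^{-o(1)}$.

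Regularity provides $0\le j<R$ with $j,j+i\in\om$. Hence the points of $\om$ that define $F(0)$, $F(1)$ and $F(i)$ are linked by at most $2R+1$ pairs of neighbours. Put
\[
\mathbf e(z)=\one\{z\in\om\}\sum_b\mathsf c(z,b)\big(f(z)-f(b)\big)^2,\qquad\text{so that }\ \bbe\,\mathbf e(z)=\mc E(f).
\]
We have found a random variable $\mc R\ge1$, with finite moments of all orders, such that for all $f$
\[
|F(1)-F(0)|^2+|F(i)-F(0)|^2\le\mc R\sum_{|z|\le\mc R}\mathbf e(z).
\]
The paths just constructed, and their translates, connect all of $\om$.

Let $\mc R_*$ be the maximum of the translates of $\mc R$ over the square $[-\rho,\rho]^2$. Any two points of this square have effective resistance at most $C\log\rho$ in its nearest neighbour graph \cite{LP}. Therefore
\[
(\osc_\rho F)^2\le C\log\rho\;\mc R_*^3\!\!\sum_{|z|\le2\rho+\mc R_*}\!\!\mathbf e(z)
\le C\log\rho\;\mc R_*^6\sum_z\Big(1+\frac{|z|}\rho\Big)^{-3}\mathbf e(z).
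\]
The last sum has mean at most $C\rho^2\mc E(f)$, and every moment of $\mc R_*$ is $O(\rho^\ep)$. H\"older's inequality with exponents $6$ and $2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walk}]
Combine the Markov property and the symmetry from Section~\ref{sec:walk} with Propositions~\ref{prop:tail} and~\ref{prop:osc}.
\end{proof}

The shift to the next cut is ergodic for $\Pi$. Indeed, the marked word determines the orbit, so by the Markov property an invariant set is determined by $\om-Y_0$. By irreducibility it is then a translation invariant set of environments, and $\bbp$ is ergodic.

\section{Long flights}\label{sec:long}
From now on, sums over $t$ run over the powers of $2$ above a large constant. An excursion is \emph{$t$-simple} if it contains a chord $\gamma$ with $t\le|\gamma|<2t$ and $\mc L\le|\gamma|+t^{0.95}$. This chord is then unique, and we call it \emph{simple}. An excursion is \emph{simple} if it is $t$-simple for some $t$. Every chord lies on an orbit, so we may include that orbit and its ranges in the measure $\nn$.

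\begin{lemma}\label{lem:simple}
The non-simple chords of length in $[t,2t)$ have $\nn$-measure at most $Ct^{-2.1}$. Moreover,
\[
\Pi(\mc L>t,\text{ the excursion is not simple})\le Ct^{-2.05}.
\]
\end{lemma}
\begin{proof}
Let $R=\lceil\log^2t\rceil$. By \eqref{reg} we may assume that the configuration is $R$-regular within distance $2t^2$ of the chord. The flight containing the chord then exceeds it in length by at most $CR$. Use mass transport to place the terminal disc of this flight at the origin.

The collisions with $D_0$ that end such flights have measure at most $CRt^{-2}$, by Lemma~\ref{lem:corr}. Fix the incoming direction. By the same lemma we obtain a line $2\nu-\theta=\mathrm{const}$ on which $\cos\ph$ ranges over an interval $(0,\zeta)$, with $\zeta\ge ct^{-1/2}$. The density on it is proportional to $\cos\ph$. So these collisions form a standard family with
\[
Z\le C\sup_\zeta\ \zeta^{-2}\sum_{k\ge c\zeta^{-1/2}}k^{-2}\le Ct^{3/4}.
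\]
By Lemma~\ref{lem:growth}, the conditional probability that one of the next $t^{0.01}$ flights is longer than $t^{0.9}$ is at most $R^Ct^{-0.14}$. Until this happens, the orbit stays in the regular region. Time reversal gives the same bound for the preceding flights. By Proposition~\ref{prop:tail}, outside a negligible set there is a cut within $t^{0.01}$ steps on each side. In the remaining case $\mc L\le|\gamma|+2t^{0.91}+CR$, so the chord is simple.

If $\mc L>t$, then outside a negligible set $N\le t^{0.01}$ and the excursion contains a chord longer than $t^{0.99}/2$. If the excursion is not simple, neither is this chord. Sum the first estimate over dyadic lengths.
\end{proof}

Let $\xi^t$ equal $\vec\gamma$ on $t$-simple excursions and $0$ elsewhere, and put $\xi^0=\xi-\sum_t\xi^t$. These vectors change sign under time reversal. The $t$-simple excursions have measure $O(t^{-2})$, and $|\xi^0|\le2t^{0.95}$ on them. With Lemma~\ref{lem:simple} this gives
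\begin{equation}\label{xi0}
\xi^0\in L^{2.04}(\Pi),\qquad\Pi(|\xi|>t)\le Ct^{-2}.
\end{equation}

We write $E[\,\cdot\,|\om]$ for conditional expectation under $\Pi$ given the environment seen from $Y_0$, and $\langle g,f\rangle=\int g(Y_0)f(Y_0)\,d\Pi$. For integrable $g$, let $\|g\|_{-1}$ be the least constant such that $|\langle g,f\rangle|\le\|g\|_{-1}\mc E(f)^{1/2}$ for all bounded $f$. Define
\[
b^t=E[\xi^t|\om],\qquad V^t=E[\xi^t\otimes\xi^t|\om].
\]
Since $\mu(\mc C_a)>0$ for every $a\in\om$, the identity $\langle G,f\rangle=\bbe F(0)$ defines a function $G\ge0$ with $\int G\,d\Pi=1$.

\begin{proposition}\label{prop:hom}
We have $\|b^t\|_{-1}\le Ct^{-0.03}$. Moreover, $V^t=A_tG+H_t+E_t$, where
\[
\|H_t\|_{-1}\le Ct^{0.96},\qquad\|E_t\|_{L^1(\Pi)}\le Ct^{-0.1}.
\]
\end{proposition}
\begin{proof}
All integrals against $\nn$ below are over chords of length in $[t,2t)$. Their total mass is $O(t^{-2})$, and the chord is independent of $\om$. Let $z\in\Z^2$ label the unit cell containing the end of the chord; its start lies in the cell of $0$. For a simple chord, the discs $Y_0$ and $Y_1$ at the ends of its excursion are within $\rho=2t^{0.95}$ of $0$ and $z$ respectively.

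Time reversal and mass transport give
\[
2\langle b^t,f\rangle=\int_{\rm simple}\vec\gamma\,\big(F(Y_0)-F(Y_1)\big)\,d\nn .
\]
Replace $Y_0$ by $0$ and $Y_1$ by $z$. By Proposition~\ref{prop:osc} and stationarity, the error is at most $Ct\cdot t^{-2}\rho^{1+\ep}\mc E(f)^{1/2}$. Next add the non-simple chords. By H\"older's inequality and Lemma~\ref{lem:simple}, the error is at most
\[
2t\int_{\text{non-simple}}\osc_{3t}F\,d\nn\le Ct\,(t^{-2.1})^{1/3}(t^{-2})^{2/3}\,t^{1+\ep}\mc E(f)^{1/2}.
\]
For small $\ep$ both errors are $O(t^{-0.03}\mc E(f)^{1/2})$. What remains is $\int\vec\gamma\,(F(0)-F(z))\,d\nn$. This vanishes, because $\bbe F(z)=\bbe F(0)$ for each chord.

In the same way,
\[
\langle V^t,f\rangle=A_t\,\bbe F(0)+\int_{\rm simple}\vec\gamma\otimes\vec\gamma\,\big(F(Y_0)-F(0)\big)d\nn-\int_{\text{non-simple}}\vec\gamma\otimes\vec\gamma\,F(0)\,d\nn .
\]
The second and third terms define $\langle H_t,f\rangle$ and $\langle E_t,f\rangle$. They are bounded by $C\rho^{1+\ep}\mc E(f)^{1/2}$ and $Ct^{-0.1}\|f\|_\infty$ respectively.
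\end{proof}

\section{Invariance principle and recurrence}\label{sec:final}
\subsection{Invariance principle}
We use the following standard estimate \cite{KV,LZ}.

\begin{lemma}\label{lem:fb}
Let $\Gamma$ be a function of the excursion that changes sign under time reversal, and let $g=E[\Gamma|\om]$. For $\alpha\ge2$,
\[
\Big\|\max_{k\le n}\Big|\sum_{j<k}g(Y_j)\Big|\,\Big\|_{L^\alpha(\Pi)}\le C_\alpha\sqrt n\,\|\Gamma\|_{L^\alpha(\Pi)},
\qquad \|g\|_{-1}\le\|\Gamma\|_{L^2(\Pi)} .
\]
Conversely, any $g$ with $\|g\|_{-1}<\infty$ has this form, with $\|\Gamma\|_{L^2(\Pi)}\le2\|g\|_{-1}$.
\end{lemma}
\begin{proof}
Replace $\Gamma$ by its conditional expectation given $(\om,Y_0,Y_1)$, and let $\Gamma_j$ be its value at step $j$. Then $\Gamma_j-g(Y_j)$ are martingale differences. By reversibility, $-\Gamma_j-g(Y_{j+1})$ are reverse martingale differences. Their sum is $-g(Y_j)-g(Y_{j+1})$. The inequalities of Burkholder and Doob give the first bound, the boundary terms being at most $n^{1/\alpha}\|g\|_\alpha$ in norm. The second bound follows from $2\langle g,f\rangle=\int\Gamma\,(f(Y_0)-f(Y_1))\,d\Pi$. The converse follows from the Riesz theorem, applied in the closure of the functions $f(Y_0)-f(Y_1)$ in $L^2(\Pi)$.
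\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ip}]
Put $\beta_n=\sqrt{n\log n}$ and $s_n=n^{1/2}(\log n)^{1/4}$. Steps 1 and 2 give statements that hold $\Pi$-almost surely. For $\bbp$-a.e.\ $\om$ they therefore hold almost surely for the walk started at any point of $\om$.

\emph{Step 1: the drift.} Let $b=E[\xi|\om]$. By \eqref{xi0}, Proposition~\ref{prop:hom} and Lemma~\ref{lem:fb}, $\|b\|_{-1}<\infty$ and $b\in L^2(\Pi)$. For $n=2^k$, write $\xi$ as the sum of
\[
\xi^0\one\{|\xi^0|\le k^{1/8}\}+\sum_{t\le k^{1/8}}\xi^t
\]
and a remainder. The first part changes sign under time reversal and is bounded by $Ck^{1/8}$. The conditional expectation of the remainder has $\|\cdot\|_{-1}\le Ck^{-c}$. Apply Lemma~\ref{lem:fb} to the two parts, with $\alpha=4$ and $\alpha=2$:
\[
\Pi\Big(\max_{m\le n}\Big|\sum_{j<m}b(Y_j)\Big|>\ep\beta_n\Big)\le C_\ep\big(k^{-3/2}+k^{-1-2c}\big).
\]
This is summable in $k$. Hence, almost surely,
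\begin{equation}\label{drift}
\max_{m\le n}\Big|\sum_{j<m}b(Y_j)\Big|=o(\beta_n).
\end{equation}

\emph{Step 2: the variance.} By Lemma~\ref{lem:fb}, the sum over $t\le n^{0.51}$ of $\max_{m\le n}|\sum_{j<m}H_t(Y_j)|$ has $L^2$ norm $O(n^{0.99})$. The function $\sum_t|E_t|$ is integrable. The Borel--Cantelli lemma along powers of $2$ and the ergodic theorem give, almost surely,
\begin{equation}\label{var}
\sum_{t\le n^{0.51}}\max_{m\le n}\Big|\sum_{j<m}(V^t-A_tG)(Y_j)\Big|=O(n).
\end{equation}
In particular $\sum_{j<n}|V^t(Y_j)|=O(n)$, uniformly in $t\le n^{0.51}$, since $V^t$ is positive semidefinite.

On a $t$-simple excursion, $t/2\le|\xi|\le3t$ and $|\xi\otimes\xi-\xi^t\otimes\xi^t|\le Ct^{1.95}$. On a non-simple excursion, $\xi=\xi^0$. So there is $U\in L^1(\Pi)$ such that, for all large $s$,
\begin{align*}
\Big|E\big[\xi\otimes\xi\,\one_{|\xi|\le s}\big|\om\big]-\sum_{t\le s}V^t\Big|&\le U+C\sum_{s/4\le t\le4s}|V^t|,\\
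E\big[|\xi|\,\one_{|\xi|>s}\big|\om\big]&\le\frac Us+C\sum_{t\ge s/4}\frac{|V^t|}t .
\end{align*}
Take $s=s_n$. By \eqref{At} we have $\sum_{t\le s_n}A_t\sim S\log n$, and the ergodic averages of $G$ tend to $1/|\Pi|$. So \eqref{var} gives, almost surely, for $0\le u\le1$,
\begin{equation}\label{qv}
\frac1{\beta_n^2}\sum_{j<nu}E\big[\xi\otimes\xi\,\one_{|\xi|\le s_n}\big|\om\big](Y_j)\longrightarrow\frac{uS}{|\Pi|}.
\end{equation}
Similarly, almost surely,
\begin{equation}\label{big}
\sum_{j<n}E\big[|\xi|\,\one_{|\xi|>s_n}\big|\om\big](Y_j)=O(n/s_n)=o(\beta_n).
\end{equation}
Here the scales $t>n^{0.51}$ contribute a quantity of mean $O(n^{0.49})$, which is again handled by the Borel--Cantelli lemma.

\emph{Step 3: the walk.} Fix a typical $\om$ and a starting disc. Split each jump as $\xi_j'+\xi_j''$, according as its length is at most $s_n$ or greater, and let $b=b'+b''$ be the corresponding splitting of the drift. Then
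\[
Y_m-Y_0=\sum_{j<m}\big(\xi_j'-b'(Y_j)\big)+\sum_{j<m}\big(\xi_j''-b''(Y_j)\big)+\sum_{j<m}b(Y_j).
\]
Uniformly in $m\le n$, the third sum is $o(\beta_n)$ by \eqref{drift}. The second is $o(\beta_n)$ in probability: stop when the sum in \eqref{big} would exceed $\ep^2\beta_n$, and use Markov's inequality. The first is a martingale with increments at most $2s_n=o(\beta_n)$. Since $|b'|^2\le4|b|^2+2s_n|b''|$, we have $\sum_{j<n}|b'(Y_j)|^2=O(n)$ almost surely. So its conditional covariance, divided by $\beta_n^2$, has the limit in \eqref{qv}. The martingale invariance principle \cite[Theorem 7.1.4]{EK} shows that $Y_{\lfloor nu\rfloor}/\beta_n$ converges to Brownian motion with covariance $S/|\Pi|$.

\emph{Step 4: the flow.} By the ergodic theorem, Kac's formula and \eqref{santalo}, the time of the $n$-th cut is almost surely asymptotic to $2\pi(1-p\pi r^2)n/|\Pi|$. The longest of the first $n$ excursions has length $o(\beta_n)$ in probability. For simple excursions this follows from $\mc L\le3|\xi|$ and Step 3. For the others it follows from Lemma~\ref{lem:simple}, by which their length is square integrable. A time change now gives the invariance principle for $q$, started from any $\mc C_a$. The covariance is $S/(2\pi(1-p\pi r^2))=\Sigma^2\,\mathrm{Id}$.

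Finally, an absolutely continuous initial distribution gives the first collision a density in $L^1(\mu)$. Words determine orbits, so this density can be approximated in $L^1$ by densities that depend only on the letters in an interval $[-m,m]$. For such a density, condition on the time and the disc $a$ of the first cut after $m$. By Proposition~\ref{prop:indep}, the subsequent itinerary has the same law as under $\mu(\,\cdot\,|\,\mc C_a)$, so Step 3 applies to it. The almost sure statements used in the time change hold by absolute continuity, and the finite initial piece does not affect the limit.
\end{proof}

\subsection{Recurrence and ergodicity}
We use a Dirichlet energy estimate of the kind familiar from critical long-range networks; compare \cite{Ber}.

\begin{proof}[Proof of Theorem \ref{thm:rec}]
Let $g(z)=\log\log(|z|+3)$ and $f_n=(1-g/g(n))_+$. If $|z|\le|z+\xi|$, then
\[
0\le g(z+\xi)-g(z)\le\frac{\log\big(1+|\xi|/(|z|+3)\big)}{\log(|z|+3)} .
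\]
By \eqref{xi0}, $\int\log^2(1+|\xi|/x)\,d\Pi\le Cx^{-2}\log x$ for $x\ge3$. Counting each edge from its endpoint nearer to the origin, we get
\[
\bbe\sum_{a,b\in\om}\mathsf c(a,b)\big(f_n(a)-f_n(b)\big)^2\le\frac C{g(n)^2}\sum_{|z|\le n}\frac1{(|z|+3)^2\log(|z|+3)}\le\frac C{g(n)} .
\]
The functions $f_n$ have finite support and tend pointwise to $1$. By Fatou's lemma, for a.e.\ $\om$ their energies tend to $0$ along a subsequence. So the walk is recurrent, by Dirichlet's principle \cite{LP}.

Fix $a\in\om$. By recurrence and Theorem~\ref{thm:walk}, almost every orbit with its ranges visits the set $\mc C_a$, which has finite measure, infinitely often. The pieces of the marked word between successive visits are independent and identically distributed, and they determine the orbit. The first return map to $\mc C_a$ is therefore a Bernoulli shift. Hence the system with ranges is conservative and ergodic, and so is its factor $T$.
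\end{proof}

\end{document}
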